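\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{obs}[thm]{Observation}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Symmetric Chain Decompositions of Alcoved Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the lattice points of a large alcoved polytope have a symmetric chain decomposition if and only if their rank numbers are symmetric, under two conditions on the shape of the polytope, neither of which can be omitted. It follows that for each $k\ge 6$ the lattice of semistandard tableaux of shape $\lambda$ with entries at most $k$ has a symmetric chain decomposition for almost all $\lambda$. The geometric input is a harmonic vector field which carries each slice of the polytope to the next while increasing every coordinate. We make this flow exact by locating the sets with small shadows, and by routing the longest chains through a switching network.
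\end{abstract}

\maketitle

\section{Introduction}

Symmetric chain decompositions have been a standard tool of extremal combinatorics since Kleitman's work on the Littlewood--Offord problem \cite{Kl}. They are easy to construct in products of chains, and hard to construct in the posets of Lie theory. The best known case is Stanley's conjecture \cite{St} that the lattice $L(m,n)$ of partitions in an $m\times n$ box has one. Riess, Lindstr\"om and West \cite{Ri,Li,We} settled $m\le4$, and Wen \cite{W5,W6} settled $m=5,6$ by computer. O'Hara \cite{OH} decomposed every $L(m,n)$ under a stronger order.

These lattices are the one-row members of a much larger family. Let $T_k(\lambda)$ be the set of semistandard tableaux of shape $\lambda$ with entries at most $k$, ordered entrywise. It is rank-symmetric, rank-unimodal and strongly Sperner, as Proctor \cite{Pr} showed using the Gelfand--Tsetlin action of $\mathfrak{sl}_2$ along its cover relations. A symmetric chain decomposition of $T_k(\lambda)$ is a crystal for the plethysm $S^\lambda(\mathrm{Sym}^{k-1}\mathbb C^2)$ whose operators change one entry by one; see \cite{Gu,OSSZ} for this point of view. Its existence is a case of a question of Donnelly, recently taken up in \cite{HRTW}.

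David, Spink and Tiba \cite{DST} placed such problems in the geometry of polytopes. They study the poset $P(n)=P\cap\frac1n\Z^d$, ordered coordinatewise, and show that a piecewise linear decomposition of $P$ satisfying a certain hyperplane condition restricts to decompositions of the posets $P(n)$. To use their theorem one must first find that decomposition. Here we ask whether one can tell from the polytope itself that $P(n)$ can be decomposed.

We answer this for \emph{alcoved} polytopes \cite{LP}, those cut out by bounds on coordinates and on differences of coordinates. They include order polytopes, Gelfand--Tsetlin polytopes, and all marked order polytopes \cite{ABS}. Two degeneracies must be excluded: two coordinates may account for half of the total rank, or the polytope may be a prism at its middle rank. We call $P$ \emph{balanced} if neither occurs. Theorem 3.2 says that for large polytopes of balanced shape, rank symmetry is the only obstruction to a symmetric chain decomposition. No unimodality, Sperner property or Lie algebra action is assumed. Theorem 3.1 deduces that $T_k(\lambda)$ can be decomposed for a set of shapes $\lambda$ of density one. We know of no earlier result covering a positive proportion of shapes for any $k\ge6$.

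We build chains outward from the middle rank, as in the theorem of Anderson and Griggs \cite{An,Gr} on posets with the normalized matching property. There are three difficulties.

The first is continuous. We need a monotone transport between the uniform measures on the slices of $P$. For a box this follows from a theorem of Efron \cite{Ef}, and sorting the coordinates of a cube gives it for the simplex underlying $L(m,n)$. A general alcoved polytope has no such description. In Theorem 3.4 we take the velocity field of least Dirichlet energy, and show that it is nonnegative.

The second is that the lattice points do not have the normalized matching property. For instance, $(a,\ldots,a)\in L(m,n)$ has only one upper cover. We show that a thin set with a small shadow must concentrate along a face on which some coordinates are maximal, and that such a face grows strictly faster than $P$. The remaining failures are small enough to be absorbed.

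The third is that limiting arguments say nothing about the lowest and highest few ranks. We reserve a bounded number of chains and pass them through a network in which they can be reconnected at will. We then end the other chains slightly faster than average, so that only reserved chains reach the extreme ranks.

The treatment of thin sets is in the spirit of concentration-compactness \cite{Lio}. The reserved chains are an absorber in the sense of \cite{RRS}, and sorting networks play a similar role in \cite{HMMP}. Our thresholds come from compactness and are not explicit. In particular, the one-row case gives Stanley's conjecture only for $n$ large in terms of $m$.

The paper is organized as follows.
\begin{itemize}
\item Section 2 contains the definitions.
\item Section 3 states the main results.
\item Section 4 deduces Theorem 3.1 and Corollary 3.3, and shows that the hypotheses are needed.
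\item Section 5 proves Theorem 3.4 and develops the discrete tools.
\item Section 6 proves Theorem 3.2.
\item Section 7 lists open problems.
\end{itemize}

\section{Definitions}

The \emph{rank} of $x\in\R^d$ is the sum of its coordinates. We always put $x_0=0$. We write $\one_J$ for the indicator vector of $J\subseteq\{1,\ldots,d\}$, $\one$ for the all-ones vector, and $\Delta$ for the convex hull of $e_1,\ldots,e_d$.

\begin{defn}
An \emph{alcoved polytope} is a $d$-dimensional polytope of the form
$$P=\{x\in\R^d:\sigma_{ij}(x):=b_{ij}-x_i+x_j\ge0\text{ for all }0\le i,j\le d\}.$$
We always take $b_{ij}=\max_P(x_i-x_j)$, and call $P$ \emph{integral} if these numbers are integers. It is a \emph{marked order polytope} if it can be defined by bounds on single coordinates together with inequalities $x_i\le x_j$.
\end{defn}

An alcoved polytope is closed under coordinatewise minimum and maximum. We translate it so that its least point is $0$. Its greatest point is then the vector $w$ of \emph{widths}, whose rank we denote by $R$. The \emph{reflection} $w-P$ is again alcoved. If $Q$ is integral, $Q[t]$ denotes its set of lattice points of rank $t$, and $Q$ is \emph{rank-symmetric} if $|Q[t]|=|Q[R-t]|$ for all $t$. A \emph{symmetric chain} is a saturated chain running from some rank $t$ to rank $R-t$.

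\begin{defn}
For $0<t<R$, the \emph{slice} $P_t$ is the set of points of $P$ of rank $t$. Its volume $f_P(t)$ is measured after forgetting one coordinate. Its \emph{growth} is $\beta_P(t)=f_P'(t)/f_P(t)$, using the right derivative. The slice is \emph{prismatic} if the facets of $P$ which cut out facets of $P_t$ are all parallel to one line.
\end{defn}

By the Brunn--Minkowski inequality, $f_P$ is log-concave. Suppose $d\ge3$. Then distinct inequalities $\sigma_{ij}\ge0$ have distinct normal directions within a slice, so each facet of $P_t$ belongs to exactly one of them. The derivative $f_P'(t)$ is the sum over these facets of area times normal speed. Hence it is continuous in $t$ and the $b_{ij}$, and it vanishes at a prismatic slice.

\begin{defn}
An alcoved polytope is \emph{balanced} if
\begin{enumerate}
\item[(a)] $w_i+w_j<R/2$ for all $i\ne j$, and
\item[(b)] the slice $P_{R/2}$ is not prismatic.
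\end{enumerate}
These conditions force $d\ge5$.
\end{defn}

\begin{defn}
At a point $p\in P$, we say that $j$ \emph{blocks} $i\ne j$, and write $i\prec j$, if $\sigma_{ij}(p)=0$. An index $i\ge1$ is \emph{free} if nothing blocks it. We put $I(p)=\{i\ge1:p_i=w_i\}$ and $A(p)=\{1,\ldots,d\}\setminus I(p)$. For $I=I(p)$, the \emph{upper face} $F_I$ consists of the points of $P$ with $x_i=w_i$ for all $i\in I$. A slice is \emph{deep} if $|A(p)|\ge3$ at each of its points.
\end{defn}

\begin{obs}
The relation $\prec$ is transitive since $\sigma_{ik}\le\sigma_{ij}+\sigma_{jk}$, and acyclic since $P$ has full dimension. The set $A(p)$ is an up-set, so its maximal elements are free. Raising its coordinates in turn shows that $F_I$ is an alcoved polytope in the coordinates $A(p)$; we measure ranks in $F_I$ as in $P$. A minimal element of $I$ can be lowered. So $F_I$ is reached from $P$ by repeatedly passing to a facet of the form $x_i=w_i$.
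\end{obs}

\begin{obs}
Let $x<y$ be lattice points of an integral alcoved polytope $Q$. If $i$ is maximal for the order $\prec$ at $x$ among the indices with $x_i<y_i$, then $x+e_i\in Q$. So covers are unit steps. Call $x$ \emph{rigid} if it has exactly one upper cover $x+e_i$. Then $x$ is the greatest point of $Q$ with its $i$th coordinate, so $x_j=\min(w_j,x_i+b_{ji})$ for all $j$. Thus each rank contains at most $d$ rigid points.
\end{obs}

\section{Main Results}

\begin{thm}
For every $k\ge6$ and $\delta>0$ there is $N$ with the following property. Let $\lambda=(\lambda_1\ge\cdots\ge\lambda_k\ge0)$ satisfy $\lambda_1-\lambda_k\ge N$, and suppose that each gap $\lambda_i-\lambda_{i+1}$ is either zero or at least $\delta(\lambda_1-\lambda_k)$. Then $T_k(\lambda)$ has a symmetric chain decomposition. In particular, the proportion of $\lambda$ with $\lambda_1\le M$ for which it has one tends to $1$ as $M\to\infty$.
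\end{thm}

\begin{thm}
Let $P$ be a balanced alcoved polytope. There are $\eta>0$ and $n_0$ with the following property. If $n\ge n_0$ and $Q$ is an integral alcoved polytope within Hausdorff distance $\eta n$ of $nP$, then $Q\cap\Z^d$ has a symmetric chain decomposition if and only if it is rank-symmetric. In particular, this equivalence holds for $P(n)$ for all large $n$.
\end{thm}

\begin{cor}
Theorem 3.2 applies to every marked order polytope with $d\ge2$ which satisfies (a).
\end{cor}

We extend functions on a slice to be constant along $\one$, and write $\dv v=\sum_i\partial_iv_i$.

\begin{thm}
Let $P$ be alcoved with $d\ge3$, and let $\Omega$ be the relative interior of a slice $P_t$. There is a harmonic map $v:\Omega\to\Delta$ with $\dv v=\beta_P(t)$ which extends harmonically across the relative interior of each facet of $\Omega$, and satisfies $v_i=v_j$ on the facet $\sigma_{ij}=0$. Here $v_0=0$. If $P_t$ is not prismatic, then $v_1,\ldots,v_d$ are positive throughout $\Omega$.
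\end{thm}

\section{Tableau lattices and other examples}

\begin{proof}[Proof of Corollary 3.3]
We check (b). Join $i$ to $j$ if $\sigma_{ij}=0$ cuts out a facet of $P_{R/2}$. If the slice is prismatic, this graph on $\{0,\ldots,d\}$ has a component $J$ not containing $0$. The edges within $J$ come from an acyclic system of inequalities $x_i\le x_j$. If $|J|\ge2$, we could raise a maximal coordinate of $J$ and lower a minimal one indefinitely without leaving the slice. So $J=\{i\}$, and no inequality defining the slice involves $x_i$. Since $0$ satisfies these inequalities, so does $(R/2)e_i$. Hence $w_i\ge R/2$, contradicting (a).
\end{proof}

\begin{proof}[Proof of Theorem 3.1]
Record, for each $r<k$, the shape formed by the entries at most $r$. This identifies $T_k(\lambda)$, reversing the order, with the lattice points of the Gelfand--Tsetlin polytope of $\lambda$. That polytope has one coordinate of width $\lambda_i-\lambda_j$ for each pair $i<j$. After deleting the coordinates of width zero, it is a marked order polytope. Put $n=\lambda_1-\lambda_k$. Every width is at most $n$, and
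$$R\ge n+\sum_{1<i<k}\big((\lambda_1-\lambda_i)+(\lambda_i-\lambda_k)\big)=(k-1)n>4n.$$
So (a) holds, for real $\lambda$ as well. Up to a power of $q$, the rank generating function is $s_\lambda(1,q,\ldots,q^{k-1})$, which is palindromic because $s_\lambda$ is symmetric and homogeneous. For each pattern of zero gaps, the permitted vectors $((\lambda_i-\lambda_k)/n)_i$ lie in a compact set on which the polytope has constant dimension and varies continuously. Finitely many applications of Corollary 3.3 cover it. The last assertion follows on letting $\delta\to0$.
\end{proof}

\begin{exmp}
Partitions with parts at most $m$, each used at most $n$ times and ordered by containment, form $P(n)$ for the parallelepiped $0\le x_i-x_{i-1}\le1$, $1\le i\le m$. It is centrally symmetric and has widths $1,\ldots,m$. For $m\ge7$ it satisfies (a), and all its facets cross the middle rank. So these posets have symmetric chain decompositions for $m\ge7$ and $n$ large.
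\end{exmp}

\begin{exmp}
Condition (b) cannot be omitted. The polytope $0\le x_1\le2$, $x_1\le\cdots\le x_5\le x_1+1$ satisfies (a), and $P(n)$ is rank-symmetric. For $4n\le t\le10n$, its $t$th rank number counts the elements of $L(4,n)$ whose rank is $t$ modulo $5$. If $5\mid n$, then $|L(4,n)|\equiv1\pmod5$. These numbers are then periodic and not constant, so $P(n)$ is not rank-unimodal.
\end{exmp}

\begin{exmp}
Equality cannot be allowed in (a). Let $S=\{x\in[0,5]^2:|x_1-x_2|\le1\}$. Then $S\times S$ is centrally symmetric, satisfies (b), and has $w_i+w_j=R/2$. Let $a_t$ and $N_t$ be the rank numbers of $S(n)$ and $(S\times S)(n)$. Then $N_{10n}-N_{10n-j}=\frac12\sum_t(a_t-a_{t+j})^2$. The sequence $a_t$ rises by unit steps to $n+1$, alternates between $n+1$ and $n$ for $n\le t\le9n$, and then falls. So the sum equals $10n+2$ for $j=1$, and is at most $8n+16$ for $j=2$. Unimodality fails for all $n\ge8$.
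\end{exmp}

\section{Tools and Techniques}

\subsection{The harmonic flow}

\begin{proof}[Proof of Theorem 3.4]
Suppose first that $P_t$ contains no vertex of $P$. Let $\mathcal A$ be the set of $v\in H^1(\Omega;\R^d)$ with $\sum v_i=1$ and $v_i=v_j$ on each facet $\sigma_{ij}=0$. Let $\nu$ be the outer normal of $\Omega$ within its hyperplane. The boundary condition says that on each facet $v\cdot\nu$ equals the speed at which that facet moves with $t$.

The set $\mathcal A$ is nonempty. Indeed, at $p\in P_t$ the relation $\prec$ has a connected component $J$ not containing $0$, as $p$ is not a vertex. The constant $\one_J/|J|$ satisfies the conditions near $p$, and we glue these constants by a partition of unity.

Differences of elements of $\mathcal A$ form the space $\mathcal A_0$ of $H^1$ vector fields on $\Omega$ tangent to the boundary. It contains no nonzero constant, so it satisfies a Poincar\'e inequality. Hence $\int|\nabla v|^2$ has a unique minimizer $v\in\mathcal A$. This $v$ is harmonic. On each facet its normal component is constant and its tangential components have zero normal derivative, so it extends by reflection.

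The nearest point of $\Delta$ to a vector $y$ of rank $1$ has coordinates $\max(y_i-\theta,0)$ for some $\theta\ge0$. Thus projection onto $\Delta$ preserves the conditions $y_i=y_j$ and $y_i=0$. It is $1$-Lipschitz, so it maps $\mathcal A$ to itself without increasing energy. By uniqueness, $v$ takes values in $\Delta$.

Next we show that $\dv v$ is constant. In orthonormal coordinates on the hyperplane, every $\xi\in\mathcal A_0$ satisfies
\begin{equation}\label{parts}
\int_\Omega\sum_{a,b}\partial_av_b\,\partial_b\xi_a=\int_\Omega\dv v\,\dv\xi.
\end{equation}
If $\xi$ vanishes near the faces of $\Omega$ of codimension two, this is integration by parts: the boundary term $\partial_\xi(v\cdot\nu)-(\xi\cdot\nu)\dv v$ vanishes on every facet. Such fields are dense in $\mathcal A_0$, as we may truncate the length of $\xi$ and then multiply by a logarithmic cutoff.

By the divergence theorem, $\dv v$ has mean $\beta=\beta_P(t)$. Solve $\nabla^2\psi=\dv v-\beta$ with $\partial_\nu\psi=0$. On a bounded convex domain, the Neumann problem with $L^2$ data has its solution in $H^2$ \cite[Theorem 3.2.1.3]{Gri}. So $\xi=\nabla\psi$ lies in $\mathcal A_0$. Its derivative is symmetric, so the left side of \eqref{parts} is $\int\nabla v\cdot\nabla\xi$, which vanishes by minimality. The right side is $\int(\dv v-\beta)^2$. Hence $\dv v=\beta$.

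If $P_t$ contains vertices, take a subsequential limit of the fields on nearby slices. These fields and their reflections are uniformly bounded and harmonic, so all the properties above persist.

Finally, each $v_i$ is positive or identically zero. Let $J$ index the positive ones, and suppose $|J|<d$. Consider a facet $\sigma_{ij}=0$ with exactly one index in $J$. The corresponding coordinate of $v$ vanishes on the facet, so $\partial_\nu v\ne0$ by Hopf's lemma. But $\partial_\nu v$ is a multiple of $\nu$, and $\nu$ is proportional to the projection of $e_i-e_j$ along $\one$, where $e_0=0$. This vector has a nonzero coordinate outside $J$, a contradiction. So all facets are parallel to $\one_J$, and $P_t$ is prismatic.
\end{proof}

\begin{lem}
Let $d\ge3$, let $F=\{x_i=w_i\}$ be a facet of $P$, and let $t$ be interior to the range of ranks of $F$. Then $\beta_F(t)\ge\beta_P(t)$. The inequality is strict if $d\ge4$ and $P_t$ is not prismatic.
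\end{lem}

\begin{proof}
Let $F^a$ be the section $x_i=a$ of $P$. The divergence theorem for $v$ on $P_t\cap\{x_i\ge a\}$ gives
$$\int_a^{w_i}\big(f'_{F^{a'}}(t)-\beta_P(t)f_{F^{a'}}(t)\big)\,da'=\int_{F^a_t}v_i.$$
Divide by $w_i-a$ and let $a\to w_i$. For $d\ge4$ the left side tends to $(\beta_F-\beta_P)f_F$. The right side is nonnegative, and by Hopf's lemma it stays bounded away from zero if $v_i>0$. For $d=3$ the same argument works for all but finitely many $t$, and we take limits from the right.
\end{proof}

\subsection{Shadows of large sets}

A \emph{frame} consists of an alcoved polytope $P$ with $d\ge3$, a slice $P_\tau$ with relative interior $\Omega$, and a sequence of triples $(Q,t,s)$ such that $Q$ is integral and alcoved, $t$ is an integer, and
$$s\to\infty,\qquad Q/s\to P,\qquad t/s\to\tau.$$
We put $\beta=\beta_P(\tau)$, suppress the index of the sequence, and pass to subsequences freely. The letters $c,C$ denote positive constants independent of the index. A lattice point $x$ is \emph{near} $p$ if $x/s$ lies in a small fixed neighbourhood of $p$. For $X\subseteq Q[t]$, let $\Gamma X$ be its set of upper covers, and put
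$$g(X)=|\Gamma X|-|X|.$$

Call a smooth map $v$ from a neighbourhood of $P_\tau$ to $\Delta$, constant along $\one$, \emph{admissible} if $v_i$ vanishes in a neighbourhood of each $p\in P_\tau$ at which $i$ is not free. For large $s$, if $x\in Q[t]$ and $v_i(x/s)>0$, then $x+e_i\in Q$. Partitions of unity give admissible fields. If $i$ is free at $p$, we can arrange that $v=e_i$ near $p$.

Let $v$ be admissible, and let $\Gamma\subseteq\Gamma X$ contain every $x+e_i$ with $x\in X$ and $v_i(x/s)>0$. Unless stated otherwise, $\Gamma=\Gamma X$. Call $y\in\Gamma$ an \emph{$i$-exit} if $y-e_i\notin X$. Send mass $v_i(x/s)$ from each $x\in X$ to $x+e_i$. Since $\sum_iv_i((y-e_i)/s)=1-\dv v(y/s)/s+O(s^{-2})$, counting the mass received gives
\begin{equation}\label{id}
|\Gamma|-|X|=\frac1s\sum_{y\in\Gamma}\Big(\dv v(y/s)+O(1/s)\Big)+\sum_i\ \sum_{i\text{-exits }y}v_i\Big(\frac{y-e_i}s\Big).
\end{equation}
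In particular $g(X)\ge-C|X|/s$ always. Moreover,
\begin{equation}\label{few}
\text{if $g(X)\le C|X|/s$ and $i$ is free at $p$, there are $O(|X|/s)$ $i$-exits near $p$.}
\end{equation}

\begin{lem}
In any frame, $g(X)\ge\beta|X|/s-o(s^{d-2})$. If $P_\tau$ is not prismatic and $|X|/|Q[t]|$ is bounded away from $0$ and $1$, then $\liminf sg(X)/|X|>\beta$.
\end{lem}

\begin{proof}
Let $v$ be the harmonic field and $\omega\subset\Omega$ a compact set. We construct admissible fields which equal $v$ on $\omega$, and whose divergence is arbitrarily close to $\beta$ in $L^1(\Omega)$.

Fix an admissible field $u$. Let $\chi$ be a cutoff which is $0$ within distance $\delta$ of the faces of $\Omega$ of codimension two, is $1$ beyond distance $2\delta$, and has gradient $O(1/\delta)$. The divergence of $\chi v+(1-\chi)u$ differs from $\beta$ by $O(\delta)$ in $L^1$.

Now take $\delta'\ll\delta$. For each facet $\sigma_{ij}=0$ choose $k\in\{1,\ldots,d\}\setminus\{i,j\}$, and let $\rho$ be the signed distance to the facet. On the support of $\chi$, replace $v$ by $v+\zeta(\rho/\delta')(e_k-v)$, where the cutoff $\zeta$ is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Since $(e_k-v)\cdot\nu=O_\delta(\rho)$, this changes the divergence by $O_\delta(\delta')$ in $L^1$. The resulting field is admissible.

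By \eqref{id}, we obtain $g(X)\ge\beta|X|/s-o(s^{d-2})+E$, where $E$ is the total $v$-weight of the exits over $\omega$. This proves the first assertion.

For the second, choose a compact convex subset of $\Omega$ over which both $X$ and its complement have at least $cs^{d-1}$ points. Take $\omega$ slightly larger. Join each such pair of points by a nearly straight path of $O(s)$ steps $e_j-e_i$, whose shape depends only on their difference. Each step is used by $O(s^d)$ pairs, so at least $cs^{d-2}$ steps leave $X$. A step from $x\in X$ to $x+e_j-e_i\notin X$ gives the $i$-exit $x+e_j$. As $v$ is positive on $\omega$, we get $E\ge cs^{d-2}$.
\end{proof}

Applying the first assertion to a whole rank, in the frame and in its reflection, gives
\begin{equation}\label{ratio}
|Q[t+1]|/|Q[t]|=1+(\beta+o(1))/s.
\end{equation}

\subsection{Shadows of thin sets}

\begin{lem}
Take a frame with $d\ge4$ and $P_\tau$ not prismatic. Suppose $|X|=o(s^{d-1})$ and $g(X)\le C|X|/s$, and that either
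\begin{enumerate}
\item[(i)] $P_\tau$ is deep and $|X|\to\infty$, or
\item[(ii)] $\beta<0$ and $|X|/s\to\infty$.
\end{enumerate}
Then $\liminf sg(X)/|X|>\beta$, and every weak limit $\mu$ of the uniform measures on $X/s$ has $\mu(\Omega)=0$. In case (i), also $|X|\ge cs^2$.

If instead $P_\tau$ is deep and $X$ is nonempty of bounded size with $g(X)\le0$, then $X$ contains a rigid point for large $s$.
\end{lem}

\begin{proof}
\emph{Step 1: the limit measure.} We claim that $\mu$-almost every $p$ either has $|A(p)|=1$ or lies in the relative interior of $F_{I(p)}$. Let $p$ be any other point of $P_\tau$, and $G$ the smallest face of $P$ containing it. Some relation at $p$ involves an element of $A(p)$, so there are a free index $i$ and an index $k\prec i$. Choose $j$ maximal in $A(p)\setminus\{i\}$. Near $p$, only $i$ can block $j$.

Put $a=e_j-e_i$, and let $\eta$ be small. From $x\in X$ near $p$ with $\sigma_{ki}(x)\le\eta s$, walk through $x,x+a,x+2a,\ldots$ for as long as we remain in $X$. Let $m$ be the last point. Each step lowers $\sigma_{ki}$, so there are at most $\eta s$ steps.

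If $m$ is not rigid, one of its covers is an $i$-exit. Indeed, if $j$ is not blocked at $m$, take $m+e_j$. Otherwise take any cover $m+e_l$ with $l\ne i$, since $m+e_l-e_i$ violates $\sigma_{ji}\ge0$.

Suppose $m$ is rigid. In case (ii), this accounts for only $O(s)=o(|X|)$ points $x$. In case (i), discard the at most $2d$ points whose walks reach a rigid point in fewer than two steps. Choose $l$ maximal in $A(p)\setminus\{i,j\}$. It is blocked at $m$ by $i$ or $j$. It is not blocked by $j$, because $m-2a\in Q$. Hence $\sigma_{li}(m)=0$ and $\sigma_{lj}(m)\ge2$, and $m-a+e_l$ is an $i$-exit.

Each exit is found in this way from $O(\eta s+1)$ points $x$. By \eqref{few}, only $O(\eta|X|)+o(|X|)$ points of $X$ near $p$ have $\sigma_{ki}\le\eta s$. Letting $\eta\to0$ shows that a neighbourhood of $p$ in $G$ is $\mu$-null, which proves the claim.

The same walk, with any free $i$, proves the last sentence of the lemma. There \eqref{few} shows that there are no $i$-exits near $p$, so $m$ is rigid.

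\emph{Step 2: cells.} Let $\delta\to0$ slowly. The \emph{type} of a lattice point $x\in Q$ is $I=\{i\ge1:\sigma_{i0}(x)<\delta s\}$. Its \emph{cell} consists of the lattice points of the same type which agree with $x$ on $I$. Put $e=d-|I|$. The cells partition $Q\cap\Z^d$, so $g(X)\ge\sum_Zg_Z$, where $g_Z$ is the value of $g(X\cap Z)$ computed inside the cell $Z$. The moves of a fixed admissible field never leave a cell, so \eqref{id} gives
$$g_Z\ge-C|X\cap Z|/s$$
uniformly. We may therefore ignore any family of cells containing $o(|X|)$ points of $X$.

By Step 1, for each $\eta>0$ all but $\eta|X|$ points of $X$ either have $e=1$, or have type $I$ and lie within $o(s)$ of $sK_I$. Here $K_I$ is a fixed compact subset of $P_\tau$ in the relative interior of an upper face $F_I$. Call points of the second kind \emph{inner}. For these types, the cells are the lattice point sets of integral alcoved polytopes which, after rescaling, converge uniformly to $F_I$. Cells with $e\le2$ are needed only in case (ii).

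Fix $\theta>0$, and call a cell with $e\ge2$ \emph{light} if it has at most $\theta s^{e-1}$ points of $X$. Fix $i\notin I$, and consider the translations by $\sum_{j\notin I\cup\{i\}}k_j(e_j-e_i)$ with $0\le k_j<L=\lceil(2\theta)^{1/(e-1)}s\rceil$. At least half of them take a given inner point of a light cell out of $X$. The index $i$ is free on $K_I$, so by \eqref{few} each translation takes only $O(L|X|/s)$ inner points out of $X$. Thus light cells contain $O_\eta(\theta^{1/(e-1)}|X|)$ inner points.

Letting $\theta\to0$ and then $\eta\to0$, we may ignore the light cells. The single cell of type $\varnothing$ is light, so $\mu(\Omega)=0$. In case (i), some cell with $e\ge3$ is not light, so $|X|\ge cs^2$.

It remains to bound $\sum g_Z$ for each remaining type $I\ne\varnothing$. If $e=1$, then $g_Z\ge0$, which suffices as $\beta<0$. If $e\ge2$, then $\beta_{F_I}(\tau)>\beta$ by Lemma 5.1 and Observation 2.5. If $e\ge3$ and $Z$ is not light, Lemma 5.2 applied to $Z$ gives $g_Z\ge(\beta_{F_I}(\tau)-o(1))|X\cap Z|/s$. We finish by proving this bound for the sum over all cells of a type with $e=2$.

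\emph{Step 3: two-dimensional cells.} Say the coordinates outside $I$ are $x_1,x_2$, and put $t'=t-\sum_{i\in I}x_i$. The two ranks of $Z$, of sizes $\ell$ and $\ell'$, form a path in the cover graph. Hence $g_Z\ge(\ell'-\ell)|X\cap Z|/\ell$, and $\ell=(f_{F_I}(\tau)+o(1))s$.

The greatest value of $x_1$ at this rank of $Z$ has the form $\min(c_1,\lfloor(t'+b_{12})/2\rfloor,t'+c_2)$. When $t'$ increases by one, it increases at least as much as the slowest of those terms which attain the minimum in the limit. The same holds for $x_2$. Therefore
$$\ell'-\ell\ge f'_{F_I}(\tau)+\kappa(-1)^{t'},$$
where $|\kappa|\le1$ and $\kappa$ is the same for all cells of type $I$. So it suffices to show that the two parities of $t'$ occur equally often, up to $o(|X|)$, among the points of $X$ of type $I$.

Fix a large $r$. Each cell holds $O(s)=o(|X|)$ points of $X$, so almost all inner points have $\sigma_{i0}(x)>dr$ for some $i\in I$. Put $r_i(x)=\min_{j\ne i}\sigma_{ij}(x)$ and $U(x)=\sum_{i\in I}r_i(x)$. At such a point $U(x)\ge r$. Otherwise we could follow inequalities with $\sigma<r$ from $i$, staying within $I$, until we closed a cycle. That is impossible, as the sum of the $\sigma$'s around a cycle is at least $cs$.

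Send mass $r_i(x)/U(x)$ from each such $x$ to $x+e_i-e_1$, for every $i\in I$. This preserves the type and reverses the parity. Every point receives at most $1+O(1/r)$, and by \eqref{few} only $O(|X|/s)$ of the mass lands outside $X$. So the two parity classes differ in size by $O(\eta+1/r)|X|+o(|X|)$, as required.
\end{proof}

\subsection{Obstacles and switches}

An \emph{obstacle} is a pair $(T,T')$, where $T\subset\Z^d$ is a finite set of points of rank $t$, and $T'$ is its image under a perfect matching by covers between ranks $t$ and $t+1$ of $\Z^d$. It is \emph{sparse} if $T$ lies in one coset of $2\Z^d$ and $T'=T+e_i$ for some $i$. For $X\subseteq Q[t]\setminus T$, put $g^*(X)=|\Gamma X\setminus T'|-|X|$.

\begin{lem}
Take a frame with $d\ge4$ and $P_\tau$ not prismatic. Take obstacles which are sparse or of bounded size, and lie within $o(s)$ of $sq$ for a fixed $q\in\Omega$. Then $g^*(X)\ge-C|X|/s$. The second assertion of Lemma 5.2, and cases (i) and (ii) of Lemma 5.3, hold with $g^*$ in place of $g$.
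\end{lem}

\begin{proof}
Let $r\le cs$ be large and at least twice the distance from $sq$ to any point of the obstacle. Suppose $X$ has $m$ points at distance between $r$ and $2r$ from $sq$. By averaging, some sphere in this shell splits $X$ into parts $X_{\rm in}$ and $X_{\rm out}$ whose shadows share $O(m/r)$ points. Thus
\begin{equation}\label{split}
g^*(X)\ge g^*(X_{\rm in})+g(X_{\rm out})-O(m/r),\qquad g^*(X_{\rm in})\ge0,
\end{equation}
where the second inequality uses the perfect matching. Taking $r=cs$ gives $g^*(X)\ge-C|X|/s$. Taking $r=o(s)$ gives the analogue of Lemma 5.2. Now suppose $X$ satisfies the hypotheses of Lemma 5.3(i) or (ii) for $g^*$.

First let $|T|$ be bounded. If $|X|\ge cs$, then $g(X)\le g^*(X)+|T|=O(|X|/s)$, so Lemma 5.3 applies to $X$. In both cases $|X|/s\to\infty$, so the difference $|T|$ is negligible. If $|X|=o(s)$, we are in case (i), and \eqref{split} and integrality give $g^*(X_{\rm in})=g(X_{\rm out})=0$. Then $|X_{\rm out}|$ is bounded by Lemma 5.3. Also $g(X_{\rm in})\le|T|$, so $X_{\rm in}$ meets at most $|T|$ lines in each of the directions $e_1-e_2$ and $e_1-e_3$. Hence $|X_{\rm in}|\le|T|^2$, contradicting $|X|\to\infty$.

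Now let the obstacle be sparse, with $T'=T+e_i$. For each small fixed $\rho$, taking $r=\rho s$ in \eqref{split} gives $g(X_{\rm out})=O_\rho(|X|/s)$. So $\mu(\Omega\setminus\{q\})=0$ by Lemma 5.3. Apply \eqref{id} with $\Gamma=\Gamma X\setminus T'$ and $v=e_i$ near $q$. It shows that there are $O(|X|/s)$ $i$-exits near $q$ outside $T'$.

From any $x\in X$ close to $sq$ we can walk $\rho s$ steps of the form $e_l-e_i$ while avoiding $T$. To do so, take at most one step to leave the coset containing $T$. Some coordinate $j\ne i$ now has the wrong parity for that coset, and we continue in a straight line with $l\notin\{i,j\}$. Only $O(\rho|X|)$ of these walks meet an exit. The others end in $X$ at distance comparable to $\rho s$ from $sq$, so there are $o(|X|)$ of them. Hence $\mu(\{q\})=0$.

Using \eqref{split} once more, we now have $|X_{\rm out}|=(1-o(1))|X|$ and $g(X_{\rm out})\le g^*(X)+o(|X|/s)$. Apply Lemma 5.3 to $X_{\rm out}$.
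\end{proof}

\begin{lem}
Let $d\ge3$, and let $\Lambda\subset\Z^d$ be a finite set of points of equal rank. There are $|\Lambda|$ disjoint saturated chains from $\Lambda$ to a translate of $\Lambda$, forming an obstacle between each two consecutive ranks, with the following property. For every even permutation $\pi$ of the chains, their union can be repartitioned into saturated chains joining the start of each chain $C$ to the end of $\pi(C)$.
\end{lem}

\begin{proof}
Identify each rank with $\Z^{d-1}$ by forgetting the last coordinate. A perfect matching between consecutive ranks is then a \emph{move}: a bijection of $\Z^{d-1}$ which adds $0$ or some $e_j$ to each point.

Sliding an axis-parallel line forward by one is a move. Sliding all the lines parallel to it instead gives the inverse, up to translation. The commutator of slides along two crossing lines is a $3$-cycle, and these $3$-cycles generate all even permutations of finite support. So a sequence of moves takes any finite labelled configuration to a translate of any other of the same size.

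Bring three chosen chains to the positions $z,z+e_1,z+e_2$. Slide along a bi-infinite monotone path through $z,z+e_1,z+e_1+e_2$. The three chains go to $z+e_1,\ z+e_1+e_2,\ z+e_2$ respectively. They could instead go to $z+e_2,\ z+e_1,\ z+e_1+e_2$, which uses the same points and permutes their continuations cyclically. Install such switches for a sequence of $3$-cycles of which every even permutation is a subproduct. Then return to a translate of $\Lambda$.
\end{proof}

\section{Proof of Theorem 3.2}

Rank symmetry is clearly necessary. For the converse, take a sequence of rank-symmetric integral alcoved polytopes $Q$ with $Q/n\to P$ and $n\to\infty$. We must show that $Q\cap\Z^d$ eventually has a symmetric chain decomposition. The statement about $P(n)$ follows by rounding each $nb_{ij}$ down. In this section $R$ denotes the top rank of $Q$, $N_t=|Q[t]|$, and $m$ is the middle rank of $P$. The function $f_P$ is symmetric about $m$.

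\begin{lem}
We have $\beta_P(\tau)>0$ for $\tau<m$. If $t<R/2$ and $t/n\to m$, then eventually $N_t\le N_{t+1}$.
\end{lem}

\begin{proof}
By Brion's theorem \cite{Br}, the generating function of $Q\cap\Z^d$ is the sum, as a rational function, of those of the tangent cones at the vertices. Split the lattice points of each cone according to the linear extensions of $\prec$, as for $P$-partitions \cite[\S3.15]{EC}. This writes $\sum N_tq^t$ as a sum of boundedly many terms
$$\frac{\pm q^a}{\prod_{i=1}^j(1-q^i)\prod_{i=1}^{d-j}(1-q^i)},\qquad a=O(n).$$
Each has a pole of order $d$ at $1$, and its other poles have order at most $\lfloor d/2\rfloor\le d-3$. Pass to a subsequence on which the signs and the $j$'s are fixed and each $a/n$ converges. Partial fractions then show that $f_P$ is a linear combination of functions $(\tau-\alpha)_+^{d-1}$, so is $C^2$. Applied after multiplying by $(1-q)^2$, they give
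$$N_{t+1}-2N_t+N_{t-1}=n^{d-3}\big(f_P''(t/n)+o(1)\big).$$
By symmetry and log-concavity, both assertions follow once we show $f_P''(m)<0$.

By (b), some facet of $P_m$ comes from a facet $F$ of $P$ not parallel to $\one$. After reflecting if necessary, $F=\{x_i=w_i\}$. By Lemma 5.1, $\rho=f_F/f_P$ has $\rho'(m)>0$. Let $\phi(a,\tau)$ be the logarithm of the volume of $P_\tau\cap\{x_i\le w_i-a\}$, for small $a\ge0$. It is concave by Brunn--Minkowski, and equals $\phi(0,\tau)-a\rho(\tau)+O(a^2)$. It lies below its tangent plane at $(0,m)$, so for small $h>0$,
$$\phi(0,m-h)-\phi(0,m)\le a\big(\rho(m-h)-\rho(m)\big)+Ca^2\le-cah+Ca^2.$$
Taking $a=ch/2C$ gives $f_P''(m)<0$.
\end{proof}

\subsection{Extending the chains by one rank}

Fix an interior point $p$ of $P$ of rank $m$. We treat the upper half of $Q$ as the lower half of its reflection, using there the reflection of $p$. Call an obstacle at rank $t$ \emph{$\epsilon$-central} if it lies within $\epsilon t$ of $tp/m$. For small $\epsilon$, large $n$ and $t<R/2$, such an obstacle lies in $Q$ by convexity.

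A \emph{step} at $t<R/2$ consists of two obstacles of equal size between ranks $t$ and $t+1$, one in $Q$ and one in its reflection, together with an identification as follows. Let $V,V'$ be what remains of $Q[t],Q[t+1]$ after removing the first obstacle. Define $W,W'$ in the same way in the reflection. The step identifies $V'$ with $W'$ by an arbitrary bijection, which will pair the two ends of each chain built so far.

A set $S\subseteq V'$ is \emph{terminal} if $V'\setminus S$ has perfect matchings by covers with both $V$ and $W$. It has size $D=N_{t+1}-N_t$. Given a terminal set, we may end the chains in $S$ and extend all the others at both ends.

\begin{prop}\leavevmode
\begin{enumerate}
\item There is $\epsilon>0$ such that every step at $t\ge1/\epsilon$ with $\epsilon$-central sparse obstacles has a terminal set.
\item For each $k$ there is $\epsilon_k>0$ such that the same holds for $t\ge1/\epsilon_k$ and $\epsilon_k$-central obstacles of size at most $k$.
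\item For each $\delta>0$ there is $\gamma\in(0,\epsilon]$ with the following property. Take a step with empty obstacles and $1/\gamma\le t\le R/4$, and let $B\subseteq V'$. If $1/\gamma\le|B|\le(1-\delta)|V'|$, some terminal set has $|S\cap B|\ge(1+\gamma)D|B|/|V'|$. If $B\ne\varnothing$ and neither $V$ nor $W$ contains a rigid point, some terminal set meets $B$.
\end{enumerate}
\end{prop}

\begin{proof}
If an assertion fails, take a sequence of counterexamples in which $\epsilon$, $\epsilon_k$ or $\gamma$ tends to zero. Then $t\to\infty$. Intersect $Q$ with $\{x\le2t\one\}$, which does not affect ranks $t$ and $t+1$. Along a subsequence we obtain a frame with $s=t$ and $\tau=1$. Its obstacles lie within $o(t)$ of $tq$, where $q=p/m\in\Omega$. Do the same for the reflection of $Q$. By \eqref{ratio}, the two frames have the same growth $\beta=\lim tD/|V'|$.

If $t=o(n)$, then $Q/t$ eventually contains any fixed dilate of $Q/n$. So the limiting slice is deep, and log-concavity gives $\beta>0$. Otherwise it is a rescaled slice of $P$ of rank at most $m$, and is deep by (a). By Lemma 6.1, $\beta>0$ unless that rank is $m$. If it is $m$, the slice is also deep in the reflected frame. In every case the slice is not prismatic, and $D\ge0$.

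From now on, shadows are taken within $V$ and $V'$. For $Y\subseteq V'$ with lower shadow $\Gamma^-Y$, put $h(Y)=|Y|-|\Gamma^-Y|$. We claim that there are constants $c,K$ for which the following eventually hold on both sides.
\begin{enumerate}
\item[(A)] If $X\subseteq V$ and $|X|\le\frac34|V|$, then either $g^*(X)=0$ and $|X|<K$, or $g^*(X)\ge(\beta+c)|X|/t$. Call sets of the first kind \emph{tight}. Over the other sets with $|X|\le t^{3/2}$, we have $tg^*(X)/|X|\to\infty$ uniformly.
\item[(B)] There is $Y_0\subseteq V'$ of size $O(t)$, empty if $\beta=0$, such that $|Y|\le\frac23|V'|$ implies
$$h(Y)\le(\beta-c)_+|Y|/t+K|Y\cap Y_0|/t.$$
\end{enumerate}

To prove (A), note that any sequence of sets $X$ has a subsequence which is of bounded size, or satisfies $|X|\to\infty$ and $|X|=o(t^{d-1})$, or has positive density. In the first case Lemma 5.4 shows that $g^*(X)$ is a nonnegative integer. The other two cases are covered by the versions of Lemmas 5.3(i) and 5.2 given in Lemma 5.4.

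If $\beta=0$, then (B) follows from (A) in the reflected frame. Suppose $\beta>0$, and take $c<\beta$. Lemma 5.4 in the reflected frame, now using case (ii), gives $h(Y)\le K|Y|/t$. It also shows that $\phi(Y)=h(Y)-(\beta-c)|Y|/t$ is negative for $Kt\le|Y|\le\frac34|V'|$. Let $Y_0$ maximize $\phi$ among sets of size at most $\frac34|V'|$, so that $|Y_0|<Kt$. As $\phi$ is supermodular, for $|Y|\le\frac23|V'|$ we have
$$\phi(Y)\le\phi(Y\cap Y_0)+\phi(Y\cup Y_0)-\phi(Y_0)\le\phi(Y\cap Y_0).$$
This gives (B).

By (A) and the submodularity of $g^*$, a union of tight sets is tight. So the union $Z\subseteq V'$ of the shadows of all tight sets, on both sides, has at most $2K$ points.

We now assign to each $y\in V'$ a probability $\theta_y$ of being ended. Let $b=|B|/|V'|$, with $B=\varnothing$ in parts (1) and (2), and let $\kappa>0$ be a small constant. Start with
$$\frac D{|V'|}\big(1+\kappa(\one_{y\in B}-b)\big).$$
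Add $K/t$ on the sets $Y_0$ of both sides, replace the value by $0$ on $Z$, and rescale so that the total is $D$. If $D=0$, simply take $\theta=0$. The rescaling factor is $1+o(1)$, because either $Y_0$ is empty or $D\to\infty$. For small $\kappa$, we have $|t\theta_y-\beta|\le c/2$ outside $Z$ and the sets $Y_0$.

We claim that every $X\subseteq V$ satisfies
\begin{equation}\label{hall}
\theta(\Gamma X)\le g^*(X).
\end{equation}
If $X$ is tight, both sides vanish. If $X$ is not tight and $|X|\le t^{3/2}$, this follows from (A), since $\theta_y=O(1/t)$. If $t^{3/2}<|X|\le|V|/2$, it again follows from (A), since $\theta(\Gamma X)\le(\beta+c/2)|\Gamma X|/t+O(1)$.

If $|X|>|V|/2$, put $Y=V'\setminus\Gamma X$. Then $|Y|\le\frac23|V'|$ and $g^*(X)\ge D-h(Y)$, so it suffices to show $\theta(Y)\ge h(Y)$. We may assume $h(Y)\ge1$. Then $|Y|$ is at least a constant multiple of $t$, so the points of $Z$ are negligible, and (B) gives $\theta(Y)\ge h(Y)$. This proves \eqref{hall}.

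By \eqref{hall} and the fractional form of Hall's theorem, there is a fractional matching with load $1$ on $V$ and load $1-\theta_y$ at each $y\in V'$. The same holds for $W$. Together they form a flow of value $|V|$ from $V$ through $V'$ to $W$, with unit vertex capacities. Such a flow is a convex combination of integral flows. So there is a random terminal set containing each $y$ with probability $\theta_y$. This proves (1) and (2).

In the first part of (3) we have $|B|\to\infty$, so $\theta(B)\ge(1+\kappa\delta-o(1))D|B|/|V'|$. In the second part, $Z$ is empty by the last sentence of Lemma 5.3, and $D>0$, so $\theta(B)>0$. Either way we contradict the choice of counterexamples.
\end{proof}

\subsection{Assembling the decomposition}

Take a small $\epsilon$ as in Proposition 6.2. Put $\delta=(\epsilon/20d)^{d-1}$, take the corresponding $\gamma$, and set $t_0=\lceil1/\gamma\rceil$ and $t_2=(d+1)t_0$. For a large constant $t_1>t_2$, let
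$$\Lambda=\Big\{2\big(a_1,\ldots,a_{d-1},-\textstyle\sum a_j\big):a_j\in\Z,\ 0\le a_j<\epsilon t_1/10d\Big\}.$$
As $N_t\le(t+1)^{d-1}$, we have $|\Lambda|\ge\delta N_{t_1}$. We may fix $t_1$ so large that, for every $Q$,
\begin{equation}\label{big}
|\Lambda|>t_1+1\qquad\text{and}\qquad|\Lambda|^\gamma>N_{t_2}^{1+\gamma}.
\end{equation}
Now let $n$ be large.

\emph{The reserved chains.} Place the network of Lemma 5.5 for $\Lambda$ just below the middle rank, within $o(n)$ of $np$. Continue its chains down to rank $t_1$ by translating $\Lambda$ along a monotone lattice path which stays within bounded distance of the segment to $0$. Continue them up to rank $R-t_1$ in the same way, towards the top of $Q$. Call these $|\Lambda|$ chains \emph{red}.

Outside the network, the red chains form $\epsilon$-central sparse obstacles. At the ranks of the network, Proposition 6.2(2) applies with $k=|\Lambda|$. So we can partition the remaining points of ranks $t_1,\ldots,R-t_1$ into \emph{blue} symmetric chains, working outward one step at a time. If $R$ is even, we start from the single points of the middle rank. If $R$ is odd, we start from the perfect matching given by the step at $t=(R-1)/2$.

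\emph{Ending the blue chains.} We now perform the steps at $t=t_1-1,\ldots,t_0$ with empty obstacles, so that chains of either colour may be ended or extended. Let $B_t$ be the number of blue chains which reach rank $t$. Initially $B_{t_1}\le(1-\delta)N_{t_1}$. As long as $B_{t+1}\ge1/\gamma$, Proposition 6.2(3) and Bernoulli's inequality let us arrange that
$$B_t\le B_{t+1}\Big(1-(1+\gamma)\frac{N_{t+1}-N_t}{N_{t+1}}\Big)\le B_{t+1}\Big(\frac{N_t}{N_{t+1}}\Big)^{1+\gamma}.$$
The blue proportion decreases, so we may iterate, and obtain $B_t\le N_t^{1+\gamma}/N_{t_1}^\gamma$. By \eqref{big}, fewer than $1/\gamma$ blue chains reach rank $t_2$.

By Observation 2.6, a rigid point of rank at most $t_1$ has $x_j=x_i+b_{ji}$ for all $j\ge1$, where $i$ is an index with all $b_{ji}\le t_1$. There is at most one such index, since $b_{ij}+b_{ji}\to\infty$ for $i\ne j$. So the ranks of these points lie in one residue class modulo $d$. The same holds in the reflection. Among any $d$ consecutive steps there is therefore one with no rigid points, and at that step we can end a blue chain. There are $dt_0$ steps below $t_2$, so we can arrange that every chain which reaches rank $t_0$ is red.

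\emph{Reconnecting.} If $i$ is free at $0\in P$, adding $e_i$ injects $Q[t]$ into $Q[t+1]$ for $t<t_0$. Use these injections, and their analogues at the top, to extend the red chains over all remaining points. We now have a partition of $Q\cap\Z^d$ into saturated chains which cross the middle, and only red chains can fail to be symmetric.

Say that a red chain $C$ runs from rank $a(C)$ to rank $R-a'(C)$. Since $Q$ is rank-symmetric and the blue chains are symmetric, $a$ and $a'$ take each value equally often. Choose a permutation $\pi$ of the red chains with $a'(\pi(C))=a(C)$. By \eqref{big}, two red chains have the same value of $a$, so we may take $\pi$ to be even. Reconnecting the network according to $\pi$ makes every chain symmetric. \qed

\section{Concluding Remarks}

Theorem 3.1 requires the nonzero gaps of $\lambda$ to be comparable. It is natural to expect that, for each $k$, all but finitely many of the lattices $T_k(\lambda)$ have symmetric chain decompositions. When the gaps have different orders of magnitude, the limiting polytope loses dimension, and the inequality of Lemma 5.1 is no longer uniformly strict. When a nonzero gap stays bounded, a single switching network no longer suffices either.

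The harmonic field does not use rank symmetry. It would be interesting to know whether large alcoved polytopes without it have nested chain decompositions, under a suitable version of Definition 2.3.

Finally, our decompositions are not explicit, and those for different $n$ are unrelated. One may ask whether every balanced integral polytope with rank-symmetric dilates has a geometric symmetric chain decomposition satisfying the strong hyperplane condition of \cite{DST}.

\begin{thebibliography}{99}
\bibitem{An} I. Anderson, \emph{Combinatorics of Finite Sets}, Oxford University Press, 1987.
\bibitem{ABS} F. Ardila, T. Bliem and D. Salazar, Gelfand--Tsetlin polytopes and Feigin--Fourier--Littelmann--Vinberg polytopes as marked poset polytopes, J. Combin. Theory Ser. A 118 (2011).
\bibitem{Br} M. Brion, Points entiers dans les poly\`edres convexes, Ann. Sci. \'Ecole Norm. Sup. 21 (1988).
\bibitem{DST} S. David, H. Spink and M. Tiba, Geometric symmetric chain decompositions, arXiv:1703.10954.
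\bibitem{Ef} B. Efron, Increasing properties of P\'olya frequency functions, Ann. Math. Statist. 36 (1965).
\bibitem{Gr} J. R. Griggs, Sufficient conditions for a symmetric chain order, SIAM J. Appl. Math. 32 (1977).
\bibitem{Gri} P. Grisvard, \emph{Elliptic Problems in Nonsmooth Domains}, Pitman, 1985.
\bibitem{Gu} \'A. Guti\'errez, Towards plethystic $\mathfrak{sl}_2$ crystals, arXiv:2412.15006.
\bibitem{HRTW} N. Harman, R. Rosas, C. Troutman III and C. Wu, Strong $\mathfrak{sl}_2$ actions and symmetric chain decompositions, arXiv:2610.24148.
\bibitem{HMMP} J. Hyde, N. Morrison, A. M\"uyesser and M. Pavez-Sign\'e, Spanning trees in pseudorandom graphs via sorting networks, preprint, 2023.
\bibitem{Kl} D. J. Kleitman, On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors, Adv. Math. 5 (1970).
\bibitem{LP} T. Lam and A. Postnikov, Alcoved polytopes I, Discrete Comput. Geom. 38 (2007).
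\bibitem{Li} B. Lindstr\"om, A partition of $L(3,n)$ into saturated symmetric chains, European J. Combin. 1 (1980).
\bibitem{Lio} P.-L. Lions, The concentration-compactness principle in the calculus of variations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).
\bibitem{OH} K. M. O'Hara, Unimodality of Gaussian coefficients: a constructive proof, J. Combin. Theory Ser. A 53 (1990).
\bibitem{OSSZ} R. Orellana, F. Saliola, A. Schilling and M. Zabrocki, From quasi-symmetric to Schur expansions with applications to symmetric chain decompositions and plethysm, arXiv:2404.04512.
\bibitem{Pr} R. A. Proctor, Solution of a Sperner conjecture of Stanley with a construction of Gelfand, J. Combin. Theory Ser. A 54 (1990).
\bibitem{Ri} W. Riess, \emph{Zwei Optimierungsprobleme auf Ordnungen}, dissertation, Erlangen, 1978.
\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, Combin. Probab. Comput. 15 (2006).
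\bibitem{St} R. P. Stanley, Weyl groups, the hard Lefschetz theorem, and the Sperner property, SIAM J. Algebraic Discrete Methods 1 (1980).
\bibitem{EC} R. P. Stanley, \emph{Enumerative Combinatorics}, Vol. 1, second edition, Cambridge University Press, 2012.
\bibitem{W5} X. Wen, A symmetric chain decomposition of $L(5,n)$, arXiv:2212.02700.
\bibitem{W6} X. Wen, A symmetric chain decomposition of $L(6,n)$, arXiv:2604.23042.
\bibitem{We} D. B. West, A symmetric chain decomposition of $L(4,n)$, European J. Combin. 1 (1980).
\end{thebibliography}

\end{document}
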